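# Long-time Ricci flow on four-manifolds of Euler characteristic zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the long-time behavior of immortal Ricci flows with scalar curvature $O(1/t)$ on closed four-manifolds of nonpositive Euler characteristic. The manifold must be aspherical. After rescaling by $1/t$, the flow collapses to a point, collapses on a finite cover to a circle of explicit length, or cuts the manifold along incompressible hypersurfaces into Seifert fibrations over negatively curved orbifolds. On a four-torus, every such flow converges exponentially to a flat metric. No symmetry, diameter bound or sectional curvature bound is assumed.

## 1. Introduction

### 1.1. Main result and geometric setting

A Ricci flow is *immortal* if it is smooth for all $t\ge0$. Such a flow is studied through the rescaled metrics $t^{-1}g(t)$. Where these have bounded geometry, volume monotonicity makes them approach Einstein metrics. Where they collapse, it gives no information. In dimension three the topology of the collapsed part is recovered from graph manifold theory and minimal surfaces [Ha, Ba]. Neither argument carries over to dimension four.

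We treat the case in which the whole four-manifold collapses. A *Seifert fibration* below is a fiber bundle in the orbifold sense.

**Theorem 1.1 (Main theorem).** *Let $M$ be a closed connected four-manifold with $\chi(M)\le0$. Let $g(t)$ be an immortal Ricci flow on $M$ whose scalar curvature satisfies $R\le C/t$. Then $\chi(M)=0$, $|\mathrm{Rm}|=O(1/t)$, and $M$ is aspherical. Exactly one of the following holds, and $\pi_1(M)$ determines which.*

1. *Nilpotent case. $M$ is an infranilmanifold and $(M,t^{-1}g(t))$ converges to a point. If $\pi_1(M)$ is virtually abelian, then $g(t)$ converges exponentially in every $C^m$ to a flat metric.*

2. *Solvable case. A finite cover $M'$ fibers over the circle with fiber a three-dimensional nilmanifold. The eigenvalues $\lambda_1,\lambda_2,\lambda_3$ of the monodromy on the Lie algebra are not all of modulus one, and $(M',t^{-1}g(t))$ converges to a circle of length*
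$$\Big(2\sum_i\log^2|\lambda_i|\Big)^{1/2}.$$
*Every blowdown limit is locally a homogeneous expanding soliton on $\mathbb R^3\rtimes\mathbb R$ or $\mathrm{Nil}^3\rtimes\mathbb R$.*

3. *Hyperbolic case. Every sequence $t_i\to\infty$ has a subsequence with the following properties. For $N\ge1$ mutually diverging sequences of base points, $(M,t_i^{-1}g(t_i))$ converges to complete orbifolds $\mathcal O_1,\dots,\mathcal O_N$ of finite volume. Each has either dimension three and curvature $-\frac14$, or dimension two and curvature in $[-\frac12,-\frac13]$. Base points that diverge from all $N$ sequences give one-dimensional limits. For large $i$, $M$ is a union of Seifert fibrations over truncations of the $\mathcal O_\alpha$, with flat fibers, and of interval bundles over infranil three-manifolds. These pieces are glued along $\pi_1$-injective hypersurfaces.*

Convergence of metric spaces is in the Gromov–Hausdorff sense.

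**Corollary 1.2.** *Every immortal Ricci flow on $\mathbb T^4$ with $R\le C/t$ converges exponentially to a flat metric. There is no such flow on $S^1\times S^3$, on $S^2\times\mathbb T^2$, or on any other closed four-manifold with $\chi=0$ that is not aspherical.*

### 1.2. Previous work and the missing global control

Lott [L3] proved that every immortal Ricci flow on $\mathbb T^3$ converges to a flat metric, and that the diameter is $O(\sqrt t)$ on Nil and Sol manifolds. He uses Bamler's Type-III estimate $|\mathrm{Rm}|\le C/t$, Bamler's description of late time slices by torus bundles [Ba], and the estimates of Lott and Šešum for invariant flows [LS]. Given the Type-III estimate, these conclusions also follow from Theorem 1.1 applied to a product with a circle.

In dimension four no description of the late time slices was available. Fang, Zhang and Zhang [FZZ] studied volume-normalized flows with bounded curvature. They showed that $\chi\ge0$, and in the collapsed case they obtained an F-structure. This does not distinguish $\mathbb T^4$ from $S^1\times S^3$. Lott [L2, Proposition 4.80] described the blowdown limits assuming that $M$ is aspherical, that the flow is Type III with diameter $O(\sqrt t)$, and that the limiting symmetry is abelian. Huang [Hu] also assumes curvature and diameter bounds. Gindi and Streets [GS] and Wood [Wo] treat flows with exact nilpotent symmetry.

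The difficulty is that, without a diameter bound, the number of collapsed directions varies in space and time. There is then no single base on which to define the reduced entropy of [L2]. One must also show that no collapsed circle bounds a disc in a distant part of the manifold.

### 1.3. The weighted entropy argument

We add a weight to the expander entropy of Feldman, Ilmanen and Ni [FIN]. If the weight is the logarithm of the volume of an exactly symmetric torus fiber, the result is Lott's reduced entropy. We show that monotonicity follows from a pointwise inequality for the weight and an auxiliary tensor. The inequality is concave, so weights belonging to fibers of different dimensions can be interpolated on $M$ itself.

Interpolated weights give estimates with a loss of $t^{o(1)}$. They also show that the collapse has a polynomial rate. This makes the errors integrable for the exact weights, first over three-dimensional bases and then over two-dimensional bases. Finally, a maximum principle for the Killing field of a compressible circle takes the place of Hamilton's minimal discs.

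### 1.4. The remaining cases

The theorem fails for $\chi>0$, as a simply connected Kähler–Einstein surface with negative Einstein constant shows. The product of such a surface with a circle shows that it fails in dimension five. We do not know whether the hypothesis $R\le C/t$ is automatic, as it is in dimension three. We do not identify the blowdown limits on nonflat infranilmanifolds, and we do not claim that the orbifolds in case 3 are independent of the subsequence.

### 1.5. Organization and conventions

Section 2 collects the external inputs. Section 3 describes the collapse quantitatively, and Section 4 develops the entropy. Section 5 classifies the limits with bases of dimension two and three. Section 6 proves incompressibility. Section 7 treats the solvable and nilpotent cases, and Section 8 assembles the proof.

We put $s=\log t$ and write $g(s)$ for $t^{-1}g(t)$, so that
$$\partial_sg=-2\,\mathrm{Ric}-g .$$
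We write $\Box=\partial_s-\Delta$. From Section 3 on, statements refer to sufficiently large $s$. A tensor is *uniformly smooth* if it and all its space-time derivatives are bounded. Positive constants $c,C$ may depend on the flow and may change from line to line.

## 2. Long-time inputs from earlier work

This section states the results that we quote and derives the Type-III estimate from them.

### 2.1. The Type-III estimate

**Proposition 2.1 (Two four-dimensional estimates).**

(a) *[Si, Theorem 3.6] If an unnormalized Ricci flow on a closed four-manifold with $\chi=0$ has $|R|\le1$ on $[0,T]$, then $\int|\mathrm{Ric}|^2(T)\le50e^{50T}\int|\mathrm{Ric}|^2(0)$.*

(b) *(Cheeger–Tian [CT] and Li; see [GJ, Theorem 3.4].) For every $\varepsilon>0$ there are $\delta,a>0$ with the following property. If a ball $B(x,1)$ in a complete four-manifold has $|\mathrm{Ric}|\le3$ and $\int|\mathrm{Rm}|^2\le\delta$, then for some $r\in[a,1]$ the mean of $r^4|\mathrm{Rm}|^2$ over $B(x,r)$ is at most $\varepsilon$.*

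The next proof follows arguments in [FZZ] and [GJ].

**Proposition 2.2 (Collapse with bounded curvature).** *Under the hypotheses of Theorem 1.1, $\chi(M)=0$, the curvature of $g(s)$ is bounded for $s\ge0$, and its volume $V(s)$ tends to zero.*

*Proof.* The maximum principle and the hypothesis give $-2\le R\le C$. Since $V'=-\int(R+2)$, the function $R+2$ is integrable over space-time. The identity
$$\frac d{ds}\int(R+2)=\int\Big(2|\mathrm{Ric}+\tfrac12g|^2-(R+2)-(R+2)^2\Big)$$
shows that $|\mathrm{Ric}+\frac12g|^2$ is integrable too. By Gauss–Bonnet,
$$\int|\mathrm{Rm}|^2=32\pi^2\chi+4\int|\mathrm{Ric}-\tfrac R4g|^2 .$$
Hence $\chi=0$ and $|\mathrm{Rm}|^2$ is integrable. It follows that $\int V\,ds<\infty$, so $V\to0$. Proposition 2.1(a), after rescaling, now gives $\int|\mathrm{Rm}|^2\to0$.

Suppose that $t\sup|\mathrm{Rm}|$ is unbounded for the unnormalized flow. Rescale at times where it attains its running maximum. We get flows on $[-1,0]$ with $|\mathrm{Rm}|\le2$, $|\mathrm{Rm}|(x_i,0)=1$ and $\sup|R|\to0$. Their limits on tangent balls are scalar flat, hence Ricci flat, so $\sup|\mathrm{Ric}|\to0$ at time $0$.

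Apply Proposition 2.1(b) at the scale $1/a$. Volume comparison shows that the mean of $|\mathrm{Rm}|^2$ over $B(x_i,1)$ is eventually at most $2\varepsilon$. Shi's estimates bound this mean below by a universal constant, which is a contradiction for small $\varepsilon$. ∎

By Shi's estimates, the curvature of $g(s)$ is uniformly smooth.

### 2.2. Collapsed limits

Given $(x,s)$, pull the flow back by the exponential map of $g(s)$ to a ball of small fixed radius in $T_xM$. Let $\Gamma_x$ be the pseudogroup of local deck transformations. Its nontrivial elements have no fixed points.

**Proposition 2.3 (Limits and fibrations [Fu, CFG, L1]).** *Every sequence $(x_i,s_i)$ with $s_i\to\infty$ has a subsequence along which $(M,g(s_i),x_i)$ converges to a pointed length space $\mathcal O$. Near each point of $\mathcal O$, the lifted flows $g(s_i+s)$ converge smoothly, and the pseudogroups converge to a local Lie group of isometries whose quotient is a neighborhood in $\mathcal O$. The Lie algebras form a locally constant sheaf $\mathfrak n$ of nilpotent algebras of time-independent Killing fields, and $\dim\mathcal O=4-\dim\mathfrak n$.*

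*If no nonzero element of $\mathfrak n$ vanishes anywhere, then $\mathcal O$ is a complete Riemannian orbifold. In that case each compact region of $\mathcal O$ is, for large $i$, the base of a Seifert fibration of a region of $M$ with infranil fibers. The projection is an almost Riemannian submersion with bounded Hessian and a Gromov–Hausdorff approximation.*

We call these data a *limit*, with *base* $\mathcal O$ and *rank* $\dim\mathfrak n$. A *zero* is a point where a nonzero element of $\mathfrak n$ vanishes. By a diagonal argument, a limit of limits is a limit.

**Proposition 2.4 (Nilpotent structures [CFG, Theorems 1.3 and 1.7]).** *For every $\varepsilon>0$ there is $\rho>0$ such that each time slice carries a metric $g'$ and a nilpotent Killing structure for $g'$, with the following properties. The metric $g'$ is $\varepsilon$-close to $g(s)$ in $C^1$, and its curvature and curvature derivatives are bounded in terms of $\varepsilon$. The orbits are compact and have diameter less than $\varepsilon$. An invariant neighborhood of each $\rho$-ball has a normal cover of injectivity radius at least $\rho$. On this cover the structure is given by a connected nilpotent group of isometries, which contains a subgroup of bounded index in the deck group.*

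We also use that this structure is constructed from local equivariant fibrations of the frame bundle by nilmanifolds of small diameter.

### 2.3. Negatively curved and almost flat spaces

**Proposition 2.5 (Thick-thin decomposition [Bo, DM]).** *A complete finite-volume orbifold of dimension two or three, with curvature in $[-\frac12,-\frac14]$, is the quotient of a Hadamard manifold by a nonelementary discrete group. It contains a unit ball whose volume is at least a universal constant. It has finitely many ends, which are cusps with $\pi_1$-injective cross-sections. In a hyperbolic three-orbifold of finite volume, the deep thin part lies in cusps and Margulis tubes. By Mostow–Prasad rigidity there are only countably many such three-orbifolds.*

**Proposition 2.6 (Almost flatness and flat stability).**

(a) *[BK, Ru] A closed manifold of diameter one and sufficiently small curvature is an infranilmanifold. The injectivity radius of its universal cover tends to infinity as the curvature tends to zero.*

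(b) *([GIK, Theorem 3.7]; see also [L3, Proposition 2.3].) An unnormalized Ricci flow that starts sufficiently $C^3$-close to a given flat torus converges exponentially in every $C^m$ to a flat metric.*

## 3. Short loops and fiber tensors

This section attaches three collapsing scales to each point. It then constructs smooth substitutes for the volume of a collapsed fiber and for the projection onto it, with quantitative errors. From here through Subsection 7.1 we assume that
$$\operatorname{diam}(M,g(s))\ge c>0 .$$

**Lemma 3.1 (Zeros).** *In any limit, the elements of $\mathfrak n$ that vanish at a point $p$ are central and form a space of dimension at most one.*

*Proof.* If $Y(p)=0$, then $\mathrm{ad}_Y$ is skew for the inner product of $1$-jets at $p$. It is also nilpotent, so it vanishes. A two-dimensional abelian subalgebra of $\mathfrak{so}(4)$ contains an invertible element. The corresponding isometries would have a nondegenerate fixed point at $p$, so nearby deck transformations would have fixed points. This is impossible. ∎

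### 3.1. Short bases

For $\gamma\in\Gamma_x$ put $X_\gamma(p)=\exp_p^{-1}(\gamma p)$. Let $\|X\|$ be the norm of the $1$-jet of $X$ at the origin, and put $|\gamma|=\|X_\gamma\|$. An isometry is determined by its $1$-jet through an ordinary differential equation. Hence $\gamma-\mathrm{id}=O(|\gamma|)$ in coordinates when $|\gamma|$ is small. Taylor's formula gives
$$\begin{gathered}X_\gamma=O(|\gamma|),\qquad \partial_sX_\gamma=O(|\gamma|^2),\qquad X_{\gamma\gamma'}=X_\gamma+X_{\gamma'}+O(|\gamma||\gamma'|),\\ \mathcal L_{X_\gamma}T=\gamma^*T-T+O(|\gamma|^2)\end{gathered}\tag{3.1}$$
for uniformly smooth $T$. These estimates hold in every $C^m$ on a fixed smaller ball and a unit time interval. They imply $|[\gamma,\gamma']|\le C|\gamma||\gamma'|$.

We use a variant of Gromov's short bases [BK]. Let $\gamma_1$ be a nontrivial element of least norm, and write $X_i=X_{\gamma_i}$. Let $\gamma_{k+1}$ have least norm among the nontrivial $\gamma$ for which the $1$-jet of $X_\gamma$ is at distance at least $|\gamma|/10$ from the span of the jets of $X_1,\dots,X_k$. If there is no such element, put $|\gamma_{k+1}|=\infty$. The fields $X_i/|\gamma_i|$ are uniformly linearly independent.

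If $|\gamma_4|\to0$ along a sequence, the limit has rank four and its base is a point. This contradicts the diameter assumption. So we can fix a small $\varepsilon_0$ with $|\gamma_4|>\varepsilon_0$ everywhere. Put
$$y_i=\log\min\{1,|\gamma_i|/\varepsilon_0\},\qquad v_k=y_1+\dots+y_k,\qquad \omega_k=X_1\wedge\dots\wedge X_k .$$
Thus $y_1\le y_2\le y_3\le y_4=0$ and $v_0=0$.

**Lemma 3.2 (Collapsing scales).**

(a) *Each $\gamma$ with $|\gamma|\le\varepsilon_0$ has the form $\gamma_1^{n_1}\gamma_2^{n_2}\gamma_3^{n_3}$, where $\sum|n_i||\gamma_i|\le C|\gamma|$ and only generators with $|\gamma_i|\le|\gamma|$ occur. Among the generators of norm at most $\varepsilon_0$, the element $\gamma_1$ is central, and $[\gamma_2,\gamma_3]=\gamma_1^q$ with $|q||\gamma_1|\le C|\gamma_2||\gamma_3|$.*

(b) *If the short basis is changed, or $(x,s)$ is moved to a nearby point, then $y_i$ changes by $O(1)$. If $y_{k+1}-y_k$ is large, then $\omega_k$ changes only by a sign and an error $O(e^{y_k+v_k})$.*

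(c) *There is a tangent ball $\widetilde B$ of fixed radius such that $\int_{B(x,1)}\varphi\ge ce^{v_3}\int_{\widetilde B}\varphi\circ\exp_x$ for all $\varphi\ge0$.*

*Proof.* (a) Suppose that $|\gamma_k|\le|\gamma|<|\gamma_{k+1}|$, so that $k\le3$. The jet of $X_\gamma$ is within $|\gamma|/10$ of the span of the first $k$ jets. Every point of that span is within $\frac12\sqrt k\,|\gamma_k|$ of an integer combination. By (3.1), multiplying $\gamma$ by a word of total length $O(|\gamma|)$ reduces its norm to at most
$$\Big(\sqrt{\tfrac34+\tfrac1{100}}+O(\varepsilon_0)\Big)|\gamma|<0.9\,|\gamma| .$$
By iteration, $\gamma$ is a word in $\gamma_1,\dots,\gamma_k$ of total length $O(|\gamma|)$. Applying this to commutators gives the relations. They put any such word in order, at a cost $O(|\gamma|^2)$ in total length.

(b) The norms of an element at nearby points and times are comparable. Let $\gamma'_j$ be the second basis. If $|\gamma'_k|\ll\min\{|\gamma_k|,\varepsilon_0\}$, then (a) and (3.1) place $X'_1,\dots,X'_k$ within relative distance $O(\varepsilon_0)$ of the span of $X_1,\dots,X_{k-1}$. This contradicts their independence.

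If the gap is large, then $X'_j=\sum_{i\le k}n_{ji}X_i+O(|\gamma'_j|^2)$ for $j\le k$, with integers $n_{ji}$. Hence $\omega'_k=\det(n_{ji})\,\omega_k+O(e^{y_k+v_k})$. Exchanging the two bases shows that the determinant is $\pm1$.

(c) By (a), at most $Ce^{-v_3}$ elements have norm at most $\varepsilon_0$. The pigeonhole principle for $1$-jets gives a bound of the same form for the multiplicity of $\exp_x$ on $\widetilde B$. ∎

Locally defined objects can be averaged over nearby base points and times, using a fixed smooth kernel on the tangent balls. We replace the $y_i$ by such averages. They change by $O(1)$, keep their order, and have uniformly smooth first derivatives.

By (a), the rank of a limit is the number of indices with $y_i\to-\infty$, and the limits of the corresponding $X_i/|\gamma_i|$ span $\mathfrak n$. By (c) and Proposition 2.2, $y_1\to-\infty$ uniformly.

Where $y_3$ is very negative, we call a point *nonabelian* if $q\ne0$. At such a point
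$$y_1\le y_2+y_3+C.\tag{3.2}$$

### 3.2. Fiber tensors

For a symmetric two-tensor $Q$ put
$$L(Q)=\langle Q,\mathrm{Ric}\rangle-\operatorname{div}\operatorname{div}Q .$$
First suppose that $X_1,\dots,X_k$ are exact time-independent Killing fields spanning a nilpotent algebra. Where their Gram matrix $G$ is invertible, put $u=\frac12\log\det G$ and let $P$ be the projection onto their span. Let $\mathcal A$ be O'Neill's integrability tensor and $R_{\rm orb}$ the scalar curvature of the orbits. Then
$$\operatorname{div}P=-\nabla u,\qquad L(P)=|\mathcal A|^2+R_{\rm orb},\qquad \Box u=-L(P)-\tfrac k2 .\tag{3.3}$$

These are pointwise consequences of the Killing equation and the bracket relations. The first follows from $\nabla_{X_a}X_b+\nabla_{X_b}X_a=-\nabla G_{ab}$ and unimodularity. For the second, take the $X_a$ orthonormal at a point. Then $\Delta u+\langle P,\mathrm{Ric}\rangle=\sum|\nabla X_a|^2-\frac12|\nabla G|^2$. Here the horizontal components give $|\mathcal A|^2$, the mixed components cancel, and the vertical ones give $R_{\rm orb}$. The third follows from $\partial_su=-\langle P,\mathrm{Ric}\rangle-\frac k2$.

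In the abelian case $R_{\rm orb}=0$. In the Heisenberg case the bracket is one component of the tensor $\mathcal A_1$ of the center, so
$$-R_{\rm orb}\le|\mathcal A_1|^2.\tag{3.4}$$

The objects $u$ and $P$ are singular at zeros. The next proposition regularizes them and transfers them to $M$.

**Proposition 3.3 (Fiber tensors).** *For $k=1,2,3$ there are functions $u_k$ and $w_k\in[0,1]$ and symmetric tensors $P_k$ on space-time such that $u_k-v_k$, $w_k$ and $P_k$ are uniformly smooth, $0\le P_k\le g$, and $\operatorname{tr}P_k=kw_k$. Put $\ell_k=L(P_k)$. For some $A_0$, on the set $\mathcal G_k=\{y_{k+1}-y_k\ge A_0\}$ we have*
$$\big|\Box u_k+\ell_k+\tfrac k2\big|+(1-w_k)\le\tfrac1{100}m_k+Ce^{y_k}.\tag{3.5}$$
*Here $m_k=\ell_k$, except that $m_3=\ell_3+\frac{101}{100}\ell_1$ at nonabelian points. Where $w_k=1$, the function $u_k$ is $\log|\omega_k|$, the tensor $P_k$ is the projection onto the span of $X_1,\dots,X_k$, and (3.3) and (3.4) hold, all up to $O(e^{y_k})$.*

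In particular, $m_k\ge-Ce^{y_k}$ on $\mathcal G_k$.

*Proof.* In Steps 1 and 2 we work in a limit along which $y_k\to-\infty$, so that the fields are exact. Let $u$ and $v$ be the limits of $\log|\omega_k|$ and $v_k$, after subtracting a common constant.

**Step 1. Obtain a lower bound near the zeros.** We claim that, when $e^{u-v}$ is small,
$$|\mathcal A|^2+|\nabla u|^2\ge ce^{-2(u-v)}.\tag{3.6}$$
Choose a basis $Y,Z_2,\dots,Z_k$ of the algebra whose $1$-jets at the given point are orthonormal and whose values there are orthogonal. Let $a=|Y|$ be the smallest length. By Lemma 3.1 and compactness, $|Z_j|\ge c$, and $[Y,Z_j]\to0$ as $a\to0$. Thus $a$ is comparable to $e^{u-v}$, and $\nabla_{Z_j}Y=\nabla_YZ_j+[Z_j,Y]\to0$.

For horizontal unit vectors $e,e'$ we have
$$\langle\nabla_eY,Y/a\rangle=a\,e(u)+O(a),\qquad |\langle\nabla_eY,e'\rangle|\le a|\mathcal A| .$$
Since $\nabla Y$ is skew and has norm close to one, (3.6) follows.

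**Step 2. Regularize.** Choose a smooth function $w(\tau)$ with $w=\tau/2$ on $[0,1]$, $w'>0$ on $[0,2)$, $w=1$ on $[2,\infty)$, and $1-w\le Cw'$. Let $\Psi'=w/\tau$, with $\Psi=\log\tau$ for $\tau\ge2$. For a small $\eta>0$ put
$$\tau=\eta^{-2}e^{2(u-v)},\qquad w_k=w(\tau),\qquad P_k=w_kP,\qquad u_k=v+\log\eta+\tfrac12\Psi(\tau).$$
These are smooth across the zeros, because $|\omega_k|^2$ and $|\omega_k|^2P$ are quadratic in $\omega_k$. From (3.3) and $P\nabla\tau=0$,
$$\begin{aligned}\ell_k&=wL(P)+2\tau w'\langle\nabla u-\nabla v,\nabla u\rangle,\\ \Box u_k&=-wL(P)-\tfrac k2w+(1-w)\Box v-2\tau w'|\nabla u-\nabla v|^2 .\end{aligned}$$
Put $J_k=w|\mathcal A|^2+2\tau w'|\nabla u|^2$. By (3.6), $J_k\ge cw'/\eta^2$. Hence
$$(1-w)+\tau w'(1+|\nabla u|)\le Cw'+C(w'J_k)^{1/2}\le C\eta J_k .$$
The left side of (3.5) is therefore $O(\eta J_k)$, and $\ell_k=J_k+w_kR_{\rm orb}+O(\eta J_k)$.

For $k=1$ we use a small fixed multiple of $\eta$, so that $w_3\le w_1$. Then (3.4) gives $w_3R_{\rm orb}\ge-J_1$. Thus $m_k\ge J_k/2$ in all cases. For small $\eta$ this proves (3.5) without the error term. Where $\tau\le1$, the inequality has a margin $c/\eta^2$, which extends to the zeros by continuity.

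**Step 3. Pass to $M$.** Where the gap is large, average $|\omega_k|^2$ and $|\omega_k|^2P$. By Lemma 3.2(b), the averages differ from each local version by $O(e^{y_k+2v_k})$. Define $u_k,w_k,P_k$ from them as in Step 2. Cut off $u_k-v_k$, $w_k$ and $P_k$ where the gap is between $A_0/4$ and $A_0/2$. By (3.2), the cutoff for $k=1$ equals one at the nonabelian points of $\mathcal G_3$.

By (3.1) and Lemma 3.2(a), the fields $X_i/|\gamma_i|$ with $i\le k$ are time-independent, preserve $g$ and $v_k$, and satisfy abelian or Heisenberg relations with a bounded structure constant, all up to $O(e^{y_k})$.

Where $\tau\ge1$, their Gram matrix is uniformly invertible. So the computations above hold there with errors $O(e^{y_k})$, and (3.6) holds on $1\le\tau\le2$ by compactness if $A_0$ is large. Where $\tau\le1$, the margin in Step 2 and compactness give (3.5) for large $A_0$. ∎

## 4. The weighted expander entropy

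This section proves the monotonicity formula and examines its case of equality. It then constructs weights that pass between fibers of different dimensions with arbitrarily small loss.

### 4.1. The monotonicity formula

A *weight* is a pair $(u,Q)$, where $u$ is a function with uniformly smooth first derivatives and $Q\ge0$ is a uniformly smooth symmetric two-tensor. Its *excess* is
$$E(u,Q)=2L(Q)+\operatorname{tr}Q-\tfrac12|Q|^2+\Box u .$$
The excess is bounded and is concave in $(u,Q)$. We write $E_\pm$ for its positive and negative parts.

**Proposition 4.1 (Monotonicity).** *For a weight $(u,Q)$, the equation*
$$2\Delta f-|\nabla f|^2+R-f+u=0\tag{4.1}$$
*has a unique solution on each time slice. The difference $f-u$ is uniformly smooth, with bounds depending only on the flow and on the derivative bounds for $u$. The mass $Z=\int e^{-f}dV$ satisfies*
$$-\frac{dZ}{ds}\ge\int\Big(2\big|\mathrm{Ric}+\nabla^2f+\tfrac12(g-Q)\big|^2+E(u,Q)\Big)e^{-f}dV.\tag{4.2}$$

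*Proof.* The equation is semilinear in $e^{-f/2}$, and $u\pm C$ are barriers. This gives a solution with $|f-u|\le C$. The maximum principle gives uniqueness. Elliptic estimates on tangent balls bound the spatial derivatives. The linearization $2\Delta-2\nabla_{\nabla f}-1$ obeys the maximum principle, which gives smoothness in $s$ and bounds for the time derivatives.

Let $\mathcal F=\int(|\nabla f|^2+R)e^{-f}$. Equation (4.1) says that $f$ is a critical point of
$$\mathcal W=\mathcal F+\int(u-f-1)e^{-f},$$
and at this point $\mathcal W=-Z$. We may therefore compute $d\mathcal W/ds$ as if $\partial_sf=-\Delta f+|\nabla f|^2-R-2$. Under this rule the total mass is constant, and Perelman's formula [Pe] gives
$$\mathcal F'=\mathcal F+2\int|\mathrm{Ric}+\nabla^2f|^2e^{-f},\qquad \Big(\int(u-f)e^{-f}\Big)'=\mathcal F+\int(2+\Box u)e^{-f}.$$
With $S=\mathrm{Ric}+\nabla^2f+\frac12g$ we obtain $-Z'=\int(2|S|^2+\Box u)e^{-f}$.

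Now $2|S|^2=2|S-\frac12Q|^2+2\langle S,Q\rangle-\frac12|Q|^2$. Integration by parts gives
$$\int\langle S,Q\rangle e^{-f}=\int\big(L(Q)+\tfrac12\operatorname{tr}Q+Q(\nabla f,\nabla f)\big)e^{-f}.$$
Since $Q\ge0$, (4.2) follows. ∎

By Lemma 3.2(c), for every $x$,
$$\int_{B(x,1)}e^{-f}\ge c\,e^{(v_3-u)(x)}.\tag{4.3}$$

**Lemma 4.2 (The case of equality).** *Suppose that $\iint E_-e^{-u}\,dV\,ds<\infty$. Then $Z$ is bounded. In any limit along which $v_3-u$ is bounded below,*
$$E_+=0,\qquad \mathrm{Ric}+\nabla^2f=\tfrac12(Q-g).\tag{4.4}$$
*Suppose also that, in this limit, $(u,Q)$ is a constant linear combination of pairs as in (3.3), with $L(Q)=0$ and $|Q|^2=\operatorname{tr}Q$. Then $f-u$ is constant and $\Delta_fu=0$, where $\Delta_f=\Delta-\nabla_{\nabla f}$.*

*Proof.* By (4.2), $Z$ is bounded and $(|S-\frac12Q|^2+E_+)e^{-f}$ is integrable over space-time. The factor in parentheses is uniformly Lipschitz. So Lemma 3.2(c) gives (4.4).

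Under the further hypotheses, $\operatorname{div}Q=-\nabla u$. Also $Q\nabla f=0$, because a limit of functions on $M$ is $\mathfrak n$-invariant. Pairing (4.4) with $Q$ gives $\Delta_fu=0$. The trace of (4.4), combined with (4.1), shows that $\varphi=f-u+2-\frac12\operatorname{tr}Q$ satisfies $\Delta_f\varphi=\varphi$. This function is bounded. Its supremum and infimum are attained in further limits, so the maximum principle gives $\varphi=0$. ∎

### 4.2. Interpolation between fibers

The next construction is modeled on the canonical polygon of a lattice [Gr].

**Proposition 4.3 (Interpolated weights).** *For $m=0,1,2$ and $\varepsilon>0$, there are a weight $(U_m,Q_m)$ and a constant $A$ such that*
$$U_m=v_m+\tfrac14y_{m+1}+O_\varepsilon(1),$$
*$E(U_m,Q_m)\ge-\varepsilon$ everywhere, and $E(U_m,Q_m)\ge\frac1{20}$ where $y_{m+1}\le-A$.*

*Proof.* Let $B$ be large. Below, $o(1)$ refers to $B\to\infty$.

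**Step 1. Construct the function.** Let $\Pi$ be the polytope of probability vectors $(p_0,\dots,p_3)$ with $\sum kp_k\le m+\frac14$. Call $p$ *saturated* if equality holds. For $z\in\mathbb R^3$ put $z_0=0$ and
$$H_0(z)=\min_{p\in\Pi}\sum_kp_k(z_k+c_k),\qquad (c_0,\dots,c_3)=(0,12B,23B,33B).$$
For almost every $z$ the minimizer $p(z)$ is a unique extreme point, and $\partial_kH_0=p_k(z)$. An unsaturated extreme point is concentrated at a single index $k\le m$.

Mollify $H_0$, $p(z)$, and the indicator function of the set where $p(z)$ is saturated, all at the scale $\sqrt B$. Evaluate the results at $z=(u_1,u_2,u_3)$, and call them $U_m$, $p_k$ and $\theta$. Since $k\mapsto v_k$ is convex and nonincreasing, $U_m=v_m+\frac14y_{m+1}+O(B)$. The first two derivatives of $p_k$ and $\theta$ are $o(1)$, and $\Box U_m=\sum p_k\Box u_k+o(1)$.

**Step 2. Locate the supports.** At the points $z$ used in the mollification, the increments of $z_k+c_k$ are
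$$(\hat y_1,\hat y_2,\hat y_3)=(y_1+12B,\ y_2+11B,\ y_3+10B)+O(\sqrt B).$$
If $p_k(z)>0$ with $k=1$ or $2$, splitting mass equally between $k\pm1$ shows that $\hat y_k\le\hat y_{k+1}$. If $p_3(z)>0$, moving mass to the index $2$ shows that $\hat y_3\le0$. So for $k\ge1$ the function $p_k$ is supported where $y_{k+1}-y_k\ge B/2$. There (3.5) holds with error $o(1)$.

If $y_{m+1}\le-20B$, then $\hat y_1,\dots,\hat y_{m+1}$ are negative. Every minimizer is then saturated, so $\theta=1$.

Now consider a nonabelian point with $p_3>0$. There $y_3\le-9B$, and (3.2) gives $y_1\le y_2-8B$. Hence $\hat y_1<\min\{\hat y_2,\hat y_3\}$. A minimizer cannot have mass at both $0$ and $3$, since merging some of it at $1$ would lower the value. Whenever $p_3(z)>0$, the minimizer is thus saturated and $p_3(z)-p_1(z)=\sum(k-2)p_k(z)\le\frac14$. After mollification,
$$p_3\le\theta,\qquad p_3-p_1\le\theta/4 .\tag{4.5}$$

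**Step 3. Construct the tensor and estimate the excess.** Let $\sigma$ be $\theta/4$ times a cutoff, varying at the scale $B$, that vanishes for $y_2-y_1\le B$ and equals one for $y_2-y_1\ge2B$. Put
$$q_1=p_1+\sigma,\qquad q_2=p_2,\qquad q_3=p_3,\qquad Q_m=\sum q_kP_k .$$
Then $L(Q_m)=\sum q_k\ell_k+o(1)$. Put $a_i=\sum_{k\ge i}p_k$. Using $\langle P_j,P_k\rangle\le\min\{j,k\}$ and (3.5), we get
$$E\ge\sum_k\big((2q_k-p_k)\ell_k-0.03\,q_km_k\big)+\tfrac12\sum_{i=1}^3a_i(1-a_i)-\tfrac12\sigma^2-o(1).$$

Each term of the first sum is at least $-o(1)$, except possibly at nonabelian points with $p_3>0$. At those points $\sigma=\theta/4$, and the terms with $k=1,3$ add up to
$$0.97\,p_3m_3+\big(0.97(p_1-p_3)-0.04\,p_3+1.97\,\sigma\big)\ell_1 .$$
By (4.5), both coefficients are nonnegative. So the first sum is at least $-o(1)$ everywhere.

The function $\sum a_i(1-a_i)$ is concave and nonnegative on $\Pi$. On saturated vectors it is at least $\frac3{16}$, because $\sum a_i=m+\frac14$. Hence
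$$E\ge\tfrac3{32}\theta-\tfrac1{32}\theta^2-o(1)\ge\tfrac1{16}\theta-o(1).$$
Take $B$ large and $A=20B$. ∎

**Corollary 4.4 (Rates of collapse).** *For every $\varepsilon>0$,*
$$\int_Me^{-v_2-y_3/4}\,dV\le C_\varepsilon e^{\varepsilon s}.\tag{4.6}$$
*If $y_k\to-\infty$ uniformly, then $y_k\le-\delta s$ for some $\delta>0$. In particular, $y_1\le-\delta s$.*

*Proof.* The weight $(U_2,Q_2)$ has $Z'\le\varepsilon Z$, which gives (4.6). If $y_k\to-\infty$ uniformly, the weight $(U_{k-1},Q_{k-1})$ eventually has $Z'\le-Z/20$. By (4.3), $Z\ge ce^{3y_k}$ at every point. ∎

## 5. Limits with negatively curved bases

This section classifies the limits of rank one and two. Between the two cases we prove that the corresponding regions of $M$ separate at a linear rate in $s$.

A limit of rank $k\in\{1,2\}$ is *standard* if it has no zeros, its base $(\mathcal O,\bar g)$ has finite volume, and it is locally
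$$g(s)=\bar g+e^{-s}G_{ab}\,dz^adz^b,\tag{5.1}$$
where $\bar g$ and $G$ are independent of $s$ and $z$. We also require the curvature of $\bar g$ to be $-\frac14$ if $k=1$, and to lie in $[-\frac12,-\frac13]$ if $k=2$.

**Lemma 5.1 (Criterion for a standard limit).** *Let $k\in\{1,2\}$, and let $(u,P_k)$ be a weight with $\iint E_-e^{-u}<\infty$. Consider a limit of rank $k$ along which $u=u_k$ on space-time neighborhoods of radius tending to infinity. Then the limit is standard, and $\operatorname{vol}\mathcal O\le C\sup Z$.*

*Proof.* On $\mathcal G_k$, (3.5) gives $E(u_k,P_k)\ge\frac12\ell_k-Ce^{y_k}$. Along the sequence, $v_3-u_k$ is bounded. So Lemma 4.2 and (3.5) give $\ell_k=0$ and $w_k=1$ in the limit. Hence there are no zeros, $\mathcal A=0$, and the metric is locally $\bar g+G_{ab}dz^adz^b$. By Lemma 4.2 again, $f-u$ is constant and $\Delta_fu=0$. The last equation says that $u$ is harmonic on $\mathcal O$.

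The general fibers in Proposition 2.3 are circles, tori or Klein bottles with translation group generated by $\gamma_1,\dots,\gamma_k$. They have volume at least $ce^{u_k}$, so the coarea formula gives the volume bound.

A harmonic function with bounded gradient on a complete orbifold of finite volume is constant, as one sees by testing against cutoffs of $\arctan u$. Thus $u$ and $f$ are constant on each time slice. Equation (4.4) becomes $\mathrm{Ric}=\frac12(P_k-g)$, so $\partial_sg=-P_k$. This gives (5.1). The horizontal part of the same equation is
$$\mathrm{Ric}_{\bar g}+\tfrac12\bar g=\tfrac14\operatorname{tr}(G^{-1}dG\otimes G^{-1}dG).$$

If $k=1$, then $G$ is constant and $\bar g$ has curvature $-\frac14$.

If $k=2$, the right side is the pullback of a metric of curvature $-2$ on the positive matrices of fixed determinant. It equals $\beta\bar g$, where $\beta-\frac12$ is the curvature of $\bar g$. Where $\beta>0$, the formula for a conformal change gives $\frac12\Delta_{\bar g}\log\beta=3\beta-\frac12$. Since $w_2=1$, the function $\beta$ is uniformly smooth. The maximum principle gives $0\le\beta\le\frac16$. ∎

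### 5.1. Three-dimensional bases

**Proposition 5.2 (Rank one).** *The integral $\int e^{-y_1}dV$ is bounded. Every limit of rank one is standard, with a uniform bound on the volume of its base. For every $A$ there is $A'$ such that, for every $D$ and all large $s$,*
$$-D\le y_2\le-A'\quad\Longrightarrow\quad y_3\le-A-1.\tag{5.2}$$

*Proof.* Use the weight $(u_1,P_1)$. On $\mathcal G_1$ we have $E_-\le Ce^{y_1}\le Ce^{-\delta s}$. Off $\mathcal G_1$ we have $E_-\le C$ and $y_2\le-\delta s+A_0$. In both cases
$$E_-e^{-u_1}\le Ce^{-\delta s}e^{-v_2-y_3/4}.$$
This is integrable by (4.6). Lemmas 4.2 and 5.1 give the first two assertions.

If (5.2) failed for every $A'$, a diagonal sequence would have a limit of rank two. Its two-dimensional base would be a pointed limit of hyperbolic three-orbifolds of bounded volume.

The base points in these orbifolds go arbitrarily deep into cusps or Margulis tubes. The boundary of such a component has a torus cover of bounded degree, with bounded area and with systole bounded below. So its intrinsic diameter is bounded. The parallel cross-sections shrink exponentially with the depth. The limit is therefore one-dimensional, a contradiction. ∎

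### 5.2. Separation of the two kinds of bases

**Proposition 5.3 (Linear separation).** *There are $b\in(0,1)$ and $\delta>0$ such that $y_3\le by_2+C$ wherever $y_2\ge-2\delta s$.*

*Proof.* **Step 1. Choose the weight.** Fix a smooth $\zeta\ge0$ with $\zeta(r)=0$ for $r\le0$ and $\zeta(r)=r-1$ for $r\ge2$. For an affine function $D(s)$ with $0\le D'\le1$, put
$$\psi=\zeta(y_2+D)-D=\max\{y_2,-D\}+O(1).$$
Then $|\Box\psi|\le C_1$, with $C_1\ge1$ independent of $D$. Where $y_2<-D$ we have $\Box\psi=-D'$.

Put $b=1/(80C_1)$ and $\varepsilon=b/80$, and require $D'\le\varepsilon$. Take the weights and the constant $A$ from Proposition 4.3, and take $A'$ from (5.2). Assume that $D>\max\{A,A'\}$. Define
$$u=bU_1+(1-b)U_2+2b\psi,\qquad Q=bQ_1+(1-b)Q_2 .$$
By concavity, $E\ge\frac1{40}$ where $y_3\le-A$, and $E\ge\frac b{40}$ where $y_2<-D$.

**Step 2. Obtain a conditional estimate.** Suppose that
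$$y_3\le-A\quad\text{wherever}\quad -D\le y_2\le-A'.\tag{5.3}$$
Then all points outside the two regions of Step 1 have $y_2>-A'$. There $u=y_1+O(1)$, so by Proposition 5.2 they carry bounded mass. Hence
$$Z'\le-\tfrac b{40}Z+C_2,$$
with $C_2$ independent of $D$. If $Z\le80C_2/b$, then (4.3) gives
$$y_3\le by_2+C_3\quad\text{wherever}\quad y_2\ge-D-1,\tag{5.4}$$
because $v_3-u\ge y_3-by_2-C$ there. The constant $C_3$ is also independent of $D$.

**Step 3. Let $D$ grow.** Choose $D_0>\max\{A,A'\}$ with $C_3-bD_0<-A-1$. With $D\equiv D_0$, condition (5.3) holds for large $s$ by (5.2). So $Z\le80C_2/b$ at some large time $s_1$.

For $s\ge s_1$ take $D=D_0+\varepsilon(s-s_1)$. As long as (5.3) holds, the bound on $Z$ persists. Then (5.4), together with (5.2) for $D_0$, gives $y_3\le-A-1$ on the larger set $-D-1\le y_2\le-A'$. Hence (5.3) holds for a further time of definite length. So (5.4) holds for all $s\ge s_1$. Take $\delta<\varepsilon/2$. ∎

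### 5.3. Two-dimensional bases

**Proposition 5.4 (Rank two).** *Every limit of rank two is standard.*

*Proof.* Use $u=u_2+\zeta(y_2+\delta s)$ and $Q=P_2$. We claim that
$$E_-e^{-u}\le Ce^{-b\delta s/4}e^{-v_2-y_3/4}.$$
Where $y_2\ge-\delta s$, Proposition 5.3 gives $\zeta(y_2+\delta s)-\frac14y_3\ge\frac14b\delta s-C$. Where $y_2<-\delta s$, either the point is in $\mathcal G_2$ and $E_-\le Ce^{-\delta s}$, or $y_3\le-\delta s+A_0$. This proves the claim, and (4.6) makes the right side integrable.

Along a sequence of rank two, $y_2\to-\infty$ while $y_3$ is bounded. Proposition 5.3 then forces $y_2<-2\delta s$. So Lemma 5.1 applies. ∎

**Corollary 5.5 (Finiteness).** *There is $A_1$ with the following properties. For every $a$ and all large $s$, the set $\{y_3\ge-a\}$ is covered by $C(a)$ unit balls and lies within distance $C(a)$ of $\{y_3>-A_1\}$. Either $y_3\to-\infty$ uniformly, or $\{y_3>-A_1\}$ meets every sufficiently late time slice.*

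*Proof.* By Proposition 5.3, a point with $y_3\ge-a$ has $y_2\ge-C(a)$ or $y_2<-2\delta s$. By (4.3), its unit ball contributes a definite amount to one of the two bounded masses used in Propositions 5.2 and 5.4. This gives the covering.

Every standard base contains a unit ball of definite volume. The values of $y_3$ at the centers of these balls are uniformly bounded below. Otherwise a diagonal sequence would have rank three and a base of dimension at least two. This defines $A_1$, and compactness gives the distance bound.

In particular, the continuous function $\max_My_3$ eventually avoids $[-A_1-1,-A_1]$. If it stays below this interval, the distance bound forces it to tend to $-\infty$. ∎

## 6. Incompressibility and the decomposition

This section studies the region with a one-dimensional base. We show that a long neck cannot be closed off by a disc bundle, and we deduce the decomposition of $M$. We write $y=y_3$.

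### 6.1. Caps and meridians

Apply Proposition 2.4 with $\varepsilon$ much smaller than $\varepsilon_0$ and than the lower bound for the diameter. Increase $A_1$ so that $|\gamma_3|\ll\rho$ on $\{y<-A_1+1\}$. There the principal orbits have dimension three, and $y$ varies by less than one on each orbit.

The orbit space is a one-manifold with boundary. By the argument of Lemma 3.1, the orbit over an endpoint is a one-sided hypersurface or a flat surface. We call such a surface a *core*. A compact connected saturated domain with nonempty boundary is therefore an interval bundle over an infranil three-manifold or a disc bundle over a core. We call the latter a *cap*.

Let $\Lambda$ be the fundamental group of an orbit in the frame bundle. It is generated by $\gamma_1,\gamma_2,\gamma_3$, with the relations of Lemma 3.2(a). These groups form a local system on the space-time region $\{y<-A_1\}$, and $\Lambda$ has finite index in the fundamental group of a principal orbit. For a cap, the kernel of $\Lambda\to\pi_1(\text{cap})$ is generated by the rotation through $2\pi$ about the core. This element is central, and we call it the *meridian*.

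For a central element $\mu=\gamma_1^{n_1}\gamma_2^{n_2}\gamma_3^{n_3}$ put $X_\mu=\sum n_iX_i$. By (3.1), this field is independent of the short basis up to a relative error $O(e^y)$. So $\log\|X_\mu\|$ changes by $O(1)$ under a unit displacement in space-time. If $\mu$ is a meridian, then $X_\mu$ approximates the rotation field, so $\|X_\mu\|$ is comparable to one at the core.

**Proposition 6.1 (No deep cores).** *There is $A$ such that, for large $s$, no core meets $\{y\le-A\}$.*

*Proof.* Suppose that there are cores with $s\to\infty$ and $y\to-\infty$. Fix $\kappa>0$ with $\kappa|\Box y|\le\frac14$.

**Step 1. A maximum principle.** We shall construct an unbounded function $F$ that is bounded on finite time intervals. Where $y$ is very negative, it will be $e^{-\kappa y}\max|X_\mu|$, with $\mu$ ranging over a locally constant finite set of central elements. Choose points with
$$F(x_i,s_i)\ge(1-1/i)\sup_{s\le s_i}F\longrightarrow\infty .\tag{6.1}$$
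We claim that $y(x_i,s_i)$ is bounded.

Otherwise a subsequence of the maximizing fields $X_\mu/\|X_\mu\|$ converges to a time-independent Killing field $Y$. After a constant is subtracted from $y$, the function $\log|Y|-\kappa y$ has a maximum at the base point, relative to nearby points and earlier times. But (3.3) with $k=1$ gives $\Box(\log|Y|-\kappa y)\le-\frac14$. This proves the claim.

**Step 2. Treat the case in which $y\to-\infty$ uniformly.** At a time when there is a core, $M$ is the union of a cap with another cap or a twisted interval bundle. So the image of $\Lambda$ has finite index in $\pi_1(M)$. This image acts on $\Lambda$ by conjugation and fixes the meridian $\mu$. Hence $\mu$ has a finite monodromy orbit.

At a nearby time, the saturation of a small cap lies inside a slightly larger cap of the original time. Since $\mu$ is trivial in that saturation, it is again a cap. The two inclusions show that its meridian is $\mu^{\pm1}$. So the core and its meridian persist for all later times.

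The function $F=e^{-\kappa y}\max|X_\mu|$, with the maximum taken over the monodromy orbit, is then unbounded. This contradicts Step 1. By Corollary 5.5, we may assume from now on that $\{y>-A_1\}$ meets every late slice.

**Step 3. Show that the meridian is locally constant.** For every $a$ there is $b(a)>a+1$ such that, for large $s$ and any cap in $\{y<-A_1\}$,
$$y\le-b(a)\ \text{at a boundary point}\quad\Longrightarrow\quad y<-a\ \text{on the cap}.\tag{6.2}$$
Indeed, by Corollary 5.5, a point of the cap with $y\ge-a$ is within bounded distance of the boundary.

Put $A_2=b(A_1+4)$. For $y(x,s)<-A_2$ and $a\in[A_1+2,A_1+4]$, consider the kernel $K$ of
$$\Lambda\longrightarrow\pi_1\big(\{y(\cdot,s)<-a\},x\big).$$
If it is nontrivial, saturating a null-homotopy puts $x$ in a cap, and $K$ lies in the group generated by the meridian. By (6.2), the smaller cap bounded by the orbit of $x$ lies in $\{y<-A_1-4\}$. So the meridian generates $K$, for every $a$ in the interval.

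Thus $K$ is independent of $a$. Since sublevel sets at nearby times are nested between one another, $K$ is locally constant in space and time on $\{y<-A_2\}$. Where it is nontrivial, let $\mu$ be its generator, up to sign. Put $A_3=b(A_2)$.

**Step 4. Bound the horizontal part of the meridian.** Consider a band $\mathcal B=\{-B'\le y<-A_2,\ s\ge s_1\}$, with $s_1$ large. Each of its points is close to a standard limit of rank $k=1$ or $2$. By Proposition 5.3, $k$ is locally constant. So is the subgroup $\Lambda_k=\langle\gamma_1,\dots,\gamma_k\rangle$. Put $h(\mu)=\sum_{i>k}|n_i|$.

*Claim 1. Along any path in $\mathcal B$, the number $h(\mu)$ changes by a bounded factor.*

If $k=2$, it is the absolute value of the class of $\mu$ in $\Lambda/\Lambda_2\cong\mathbb Z$, so it is constant.

If $k=1$, we use Mostow rigidity, as Hamilton does in [Ha]. In the limit, $\gamma_2$ and $\gamma_3$ induce commuting elements of $\pi_1(\mathcal O)$ near the identity. Their logarithms in $\mathfrak{sl}_2(\mathbb C)$ are proportional over $\mathbb C$. They are independent over $\mathbb R$, by the independence of a short basis. So they define a point of the Teichmüller space of $\Lambda/\Lambda_1\cong\mathbb Z^2$.

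The set $\mathcal S$ of all points obtained in this way from short bases is compact, by a diagonal argument. It is countable, by Proposition 2.5. Thus $GL_2(\mathbb Z)\mathcal S$ is closed and countable, and each of its points is the center of a circle of radius between $1$ and $2$ that misses it. By compactness of $\mathcal S$, there is $\varepsilon'>0$ such that all $\varepsilon'$-chains in $GL_2(\mathbb Z)\mathcal S$ have uniformly bounded diameter.

For large $s_1$, a path in $\mathcal B$ yields such a chain: approximate closely spaced points by limits and transport the marking. Since $h(\mu)^2$ is comparable to the extremal length of $\mu$, Claim 1 follows.

*Claim 2. For each $B$, the number $h(\mu)$ is bounded on the part of $\{-B\le y\le-A_3\}$ where $K$ is nontrivial.*

Let $C_0\ge|\partial_sy|$. We may assume that $B>A_3+C_0$, and we take $B'=b(B+C_0+1)$. Start from a point with $-B-C_0\le y\le-A_3$.

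If $y>-B$, move inward along the cap until $y=-B$ or the core is reached. If $y<-B$, move outward until $y=-B$. This is possible because the slice meets $\{y>-A_1\}$. By (6.2), both paths stay in $\mathcal B$. Unless the core has been reached, go back one unit in time and repeat.

The process ends at a core, where $\|X_\mu\|$ and hence $h(\mu)$ are bounded, or at a time near $s_1$, where $h(\mu)$ is bounded by compactness. Claim 1 now gives Claim 2.

**Step 5. Conclude.** Where $K$ is nontrivial, let $F$ be $e^{-\kappa y}|X_\mu|$ times a cutoff that equals one for $y\le-A_3-1$ and zero for $y\ge-A_3$. Put $F=0$ elsewhere. The deep cores make $F$ unbounded. By Step 1, $y$ is bounded at the points (6.1), so $\|X_\mu\|\to\infty$ there.

In a standard limit, the dilations of the coordinates $z$ in (5.1) identify the time slices together with their local groups. So at a fixed point, $y$ varies in time by at most a constant $C_4$.

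Move inward from $x_i$ until $y\le-A_3-C_4-2$ or the core is reached, and call the endpoint $x'_i$. By Corollary 5.5 the distance moved is bounded. Since $\|X_\mu\|\to\infty$, the core is not reached.

By Claim 2, $\sum_{j>k}n_jX_j$ is bounded at $x'_i$. Hence $X_\mu/\|X_\mu\|$ subconverges there to a nonzero element of $\mathfrak n$. By (5.1), its length is positive and proportional to $e^{-s/2}$. For each fixed $T$ and large $i$, it follows that
$$F(x'_i,s_i-T)\ge c\,e^{T/2}F(x_i,s_i),$$
with $c$ independent of $T$. For large $T$ this contradicts (6.1). ∎

### 6.2. The decomposition

**Theorem 6.2 (The hyperbolic case).** *If $y_3$ does not tend to $-\infty$ uniformly, then case 3 of Theorem 1.1 holds. The manifold $M$ is aspherical, and $\pi_1(M)$ contains a nonabelian free group.*

*Proof.* Take $A>A_1$ as in Proposition 6.1. Given $s_i\to\infty$, cover $\{y\ge-A\}$ by boundedly many unit balls. Pass to a subsequence, and keep one sequence of centers from each group that stays at bounded mutual distance. We obtain $N\ge1$ standard limits with bases $\mathcal O_\alpha$. By Corollary 5.5, every sequence diverging from these centers has rank three.

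Truncate the $\mathcal O_\alpha$ far out in their cusps. Proposition 2.3 gives disjoint Seifert fibered domains $M_\alpha\subset M$ over the truncations, and their complement lies in $\{y<-A\}$.

In a cusp, the pulled-back Busemann function has bounded Hessian and changes at almost unit rate along the geodesics normal to the orbits of Subsection 6.1. Its level sets are therefore isotopic to orbits. After this isotopy, Proposition 6.1 shows that each complementary component is an interval bundle.

The pullback of $M_\alpha$ to the universal cover of its base is a fiber bundle with flat fiber over a contractible space. So $M_\alpha$ is aspherical, and $\pi_1(M_\alpha)$ is an extension of $\pi_1(\mathcal O_\alpha)$ by the fundamental group of the fiber. The same holds over each cusp cross-section. Hence the boundary components are aspherical and $\pi_1$-injective in $M_\alpha$. They are also $\pi_1$-injective in the interval bundles.

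Thus $M$ is a graph of aspherical spaces with injective edge maps. It is aspherical, and all pieces are $\pi_1$-injective. A nonabelian free subgroup of $\pi_1(\mathcal O_\alpha)$ lifts to $\pi_1(M_\alpha)$. ∎

## 7. The solvable and nilpotent cases

It remains to treat flows whose bases all have dimension at most one.

### 7.1. The solvable case

In the nonabelian case below, the tensor $Q$ is the soliton derivation of the Heisenberg group. This choice is suggested by the monotone quantities of Böhm–Lafuente [BL] and Gindi–Streets [GS].

**Theorem 7.1 (Collapse to a circle).** *If the diameter is bounded below and $y_3\to-\infty$ uniformly, then case 2 of Theorem 1.1 holds.*

*Proof.* **Step 1. Determine the topology.** By Proposition 6.1 there are no cores. So $M$ is Seifert fibered over a closed one-orbifold, and $\Lambda$ is a normal subgroup of $\pi_1(M)$ with virtually infinite cyclic quotient. We replace $M$ by a finite cover with group $\Lambda\rtimes\mathbb Z$. It is a nilmanifold bundle over the circle.

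The orbits have no focal points. Riccati comparison, as in [L3, Lemma 4.3], bounds their second fundamental forms. In a limit, a central Killing field with a zero would thus vanish along a normal geodesic, and hence on an open set. By Lemma 3.1, no limit has zeros. After decreasing $\eta$ in Proposition 3.3, we have $w_3=1$ everywhere, and also $w_1=1$ if $\Lambda$ is nonabelian.

**Step 2. Bound the diameter.** Put
$$(u,Q)=(u_3,P_3)\qquad\text{or}\qquad (u,Q)=\tfrac23(u_1+u_3,\ P_1+P_3),$$
according as $\Lambda$ is abelian or not. In both cases $|Q|^2\le\operatorname{tr}Q$, with equality in limits. By (3.3), (3.4) and Corollary 4.4,
$$E\ge L(Q)-Ce^{-\delta s},\qquad L(Q)\ge-Ce^{-\delta s}.$$
So $Z'\le Ce^{-\delta s}Z$. Hence $Z$ is bounded and Lemma 4.2 applies.

Up to $O(1)$, the function $v_3-u$ is $0$ or $\frac13(y_2+y_3-y_1)$. By (3.2) it is bounded below. Now (4.3) bounds the number of disjoint unit balls, and hence the diameter.

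**Step 3. Identify the limits.** A limit has the form $dr^2+G(r)$ over a circle of some length $\ell>0$, where $G(r)$ is a left-invariant metric on the orbit. By Lemma 4.2, $L(Q)=0$ and $\Delta_fu=0$. Since the base is compact, $u$ and $f$ are constant. So $\mathrm{Ric}=\frac12(Q-g)$.

In the nonabelian case put $\beta=-R_{\rm orb}$. It is a constant multiple of $e^{4u_1-2u_3}$, and hence of $e^{6u_1}$. From $L(Q)=0$ we get
$$\beta=|\mathcal A_1|^2=L(P_1)=\tfrac16+\Delta u_1 .$$
Evaluating at the maximum and the minimum of $u_1$ gives $\beta\equiv\frac16$. So $u_1$ and $u_3$ are constant.

In both cases the intrinsic Ricci tensor of an orbit is now the restriction of $\frac12(Q-g)$. The tangential equation then reads $G''=G'G^{-1}G'$. So $G(r)=G(0)e^{2rD}$, with $D$ self-adjoint and traceless. The normal equation is $\operatorname{tr}D^2=\frac12$.

In the nonabelian case, equality in (3.4) says that $D$ preserves the center, and constancy of $u_1$ says that $D$ vanishes there. So in both cases $D$ is a derivation, and the metric is left-invariant on the semidirect product defined by $D$. The tensor $Q$ is a derivation of this product, so the metric is an expanding soliton.

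Continuation of $\mathfrak n$ around the circle is a linear map that carries $G(r)$ to $G(r+\ell)$. Iterating it shows that its eigenvalues have the same moduli as those of $e^{\pm\ell D}$. On the other hand, it is the limit of the matrices of the monodromy in normalized short bases. So its eigenvalues are the $\lambda_i$. Therefore $\ell^2/2=\sum\log^2|\lambda_i|$. This determines $\ell$ independently of the subsequence, and it shows that some $|\lambda_i|\ne1$. ∎

### 7.2. The nilpotent case

We now drop the lower bound on the diameter.

**Theorem 7.2 (Collapse to a point).** *If $\liminf_{s\to\infty}\operatorname{diam}(M,g(s))=0$, then case 1 of Theorem 1.1 holds.*

*Proof.* **Step 1. Show that the diameter tends to zero.** By Proposition 2.6(a), $M$ is an infranilmanifold. A limit whose base is a point is locally a left-invariant flow on a nilpotent group, with bounded curvature for all $s\in\mathbb R$.

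Every four-dimensional nilpotent metric Lie algebra has an orthonormal basis whose structure constants $c_{ij}^k$ vanish unless $k\ge i+j$. Let $Q=\frac13\operatorname{diag}(1,2,3,4)$. The standard curvature formulas give
$$R=-\tfrac14\sum(c_{ij}^k)^2,\qquad \mathrm{Ric}\ge Rg,\qquad \langle\mathrm{Ric},Q\rangle=\tfrac1{12}\sum(k-i-j)(c_{ij}^k)^2\ge0 .$$
So $-R\le\langle\mathrm{Ric},Q-g\rangle\le\sqrt{2/3}\,|\mathrm{Ric}|$, and
$$R'=2|\mathrm{Ric}|^2+R\ge3R^2+R .$$
Since $R$ is bounded as $s\to-\infty$, we conclude that $R\ge-\frac13$ and $\mathrm{Ric}\ge-\frac13g$.

By compactness, a late slice of sufficiently small diameter has $\mathrm{Ric}\ge-\frac25g$, and so $\partial_sg\le-\frac15g$. Once the diameter is that small, it therefore decreases to zero.

**Step 2. Treat the flat case.** We argue as in [LS, Claim 2.16]. If $\pi_1(M)$ is virtually abelian, pass to a finite torus cover and rescale a sequence of late slices to diameter one. The curvature and all its derivatives tend to zero. By Proposition 2.6(a), the universal covers converge smoothly to $\mathbb R^4$.

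The deck groups subconverge to a cocompact abelian group of Euclidean isometries. This group consists of translations, since it preserves the minimal displacement set of each of its elements. Choose four deck transformations that converge to independent translations. They commute, so the quotients by the groups they generate converge smoothly to a flat torus. These quotients are finite covers of $M$.

By Proposition 2.6(b), the unnormalized flow on one of these covers converges exponentially to a flat metric. Hence so does the flow on $M$. ∎

## 8. Proof of the main theorem

*Proof of Theorem 1.1.* Proposition 2.2 gives $\chi(M)=0$ and the Type-III estimate. If the normalized diameter has lower limit zero, Theorem 7.2 gives case 1. Otherwise Theorem 7.1 gives case 2 when $y_3\to-\infty$ uniformly, and Theorem 6.2 gives case 3 when it does not. In each case $M$ is aspherical.

In case 1 the group $\pi_1(M)$ is virtually nilpotent. In case 2 it is virtually polycyclic but not virtually nilpotent. In case 3 it contains a nonabelian free group. So the cases are exclusive and are distinguished by $\pi_1(M)$. ∎

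Corollary 1.2 follows, since an abelian fundamental group can occur only in case 1.
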